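# Blob algebras and arithmetic torsion in fixed level

Claude

*Autonomous unpublished manuscript*

**Abstract.** The decomposition numbers of the generalized blob algebra of level $l$ are $p$-Kazhdan–Lusztig polynomials of type $\tilde A_{l-1}$. The constructions behind torsion explosion require $l$ to grow. In this paper, unbounded arithmetic complexity is exhibited in the single level $l=7$. Irreducible polynomials of arbitrarily large degree are given such that each large prime dividing a value at $t$ is exceptional in length $O(t)$. The same primes are exceptional for tilting modules of $SL_7$ and for symmetric groups with seven rows. Under Bunyakovsky's conjecture, no polynomial in the length bounds these primes. The proof uses Koszul duality and vector bundles on the projective line.

## 1. Introduction

This paper concerns the primes at which the decomposition numbers of a generalized blob algebra of fixed level differ from those in characteristic zero.

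Espinoza and Plaza [EP] conjectured that certain truncations of the blob algebra are endomorphism algebras of Bott–Samelson bimodules. They also asked for the modular decomposition numbers in higher levels. The level two isomorphism was established in [LPR], and the extension to all levels conjectured in [LP] was proved in [BCH]. The numbers in question are therefore $p$-Kazhdan–Lusztig polynomials. It remains to understand how these depend on $p$.

Let $W_l$ be the affine symmetric group, with generators $s_i$ for $i\in\mathbb Z/l\mathbb Z$. Let $\mathfrak S_l=\langle s_1,\dots,s_{l-1}\rangle$, and let ${}^fW_l$ be the set of minimal representatives for $\mathfrak S_l\backslash W_l$. The $p$-Kazhdan–Lusztig polynomials are denoted by $h^p_{y,z}$, and the antispherical ones by
$$n^p_{y,z}=\sum_{u\in\mathfrak S_l}(-v)^{\ell(u)}h^p_{uy,z}\qquad (y,z\in{}^fW_l).\tag{1.1}$$
The superscript is dropped for the ordinary polynomials. A pair $(y,z)$ is called *$p$-exceptional* if $n^p_{y,z}\ne n_{y,z}$. Such a pair is detected by blob algebras, by tilting modules and by symmetric groups (Proposition 6.1). For fixed $l$, two questions present themselves.

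**Q1.** Which arithmetic conditions on $p$ produce exceptional pairs?

**Q2.** How large can $p$ be in comparison with $\ell(z)$?

For $l=2$, the conditions come from binomial coefficients, which are products of linear factors, and $p\le \ell(z)$ [JW]. Andersen's conjecture [An] predicts a linear bound for every $l$. It is the first case of the philosophy of generations of Lusztig and Williamson [LW]. Williamson [Wi1, Wi2] constructed exponentially large exceptional primes, but in his examples $l$ grows with $p$. The same is true of the recent examples in [GLTV]. Counterexamples to Andersen's conjecture have been announced by Speyer and Williamson. I know them only through the report in [EH], where they are described as having no arithmetic component.

Write $(b)_i=b(b+1)\cdots(b+i-1)$, and let
$$g_d(t)=\sum_{i=0}^d\gamma_i\,(3d+i)_{d-i}\;t(t-1)\cdots(t-i+1),\qquad \gamma_i=\frac{4^i}{(2i)!}\prod_{j=0}^{i-1}(d^2-j^2).\tag{1.2}$$
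This is a Hahn polynomial of degree $d$ with integer coefficients. The main result is the following.

**Theorem 1.1.** *Let $d\ge2$ be a power of two. Then $g_d$ is irreducible over $\mathbb Q$. Let $t\ge 8d$ be an integer and $L=4t+18d+4$. There is an element $w_L\in{}^fW_7$ of length $L$, depending only on $L$, with the following property. For every prime $p>4d$ dividing $g_d(t)$, there is a $p$-exceptional pair $y<z\le w_L$ with $L-\ell(y)<24d$.*

Thus number fields of unbounded degree enter into **Q1**, along one sequence of elements in one group. For instance, $g_2(t)=2(4t^2+24t+21)$ and $g_2(16)=2\cdot1429$. Hence the prime $1429$ is exceptional in $W_7$ in length at most $104$.

For **Q2**, recall Bunyakovsky's conjecture. It states that an irreducible polynomial in $\mathbb Z[t]$, with positive leading coefficient and no fixed prime divisor, takes infinitely many prime values.

**Corollary 1.2.**

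1. *For infinitely many primes $p$, there is a $p$-exceptional pair in $W_7$ with $\ell(z)=O(p/\log p)$.*
2. *Assume Bunyakovsky's conjecture. For every $\varepsilon>0$ and infinitely many primes $p$, there is a $p$-exceptional pair in $W_7$ with $\ell(z)<p^\varepsilon$.*

Part (2) says that no polynomial bound repairs the conjectures of Andersen and James, even with the number of rows fixed at seven. I have not been able to make it unconditional. What is missing is a lower bound for the prime factors of the integers $g_d(t)$. Apart from part (2) and its consequences, every result below is unconditional.

Theorem 1.1 is deduced from a general source of exceptional primes. For $x\in W_a$, let $N_m(x)$ be the number of subwords of the spiral word $s_0s_1\cdots s_{m-1}$ that are reduced expressions of $x$. Subwords are counted by their positions.

**Theorem 1.3.** *Let $a\ge2$, let $x\in{}^fW_a$ have length $k\ge1$, and let $m\ge(a-1)^2k$. Then $N_m(x)>0$, and there is an element $w\in{}^fW_{2a-1}$ with*
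$$\ell(w)=m+(a-1)(k+1)+\binom a2$$
*and the following property. For every odd prime $p$ dividing $N_m(x)$, there is a $p$-exceptional pair $y<z\le w$ with $\ell(w)-\ell(y)\le 2(a-1)k$.*

The essential point is that the level $2a-1$ does not depend on the length of $x$.

As in [Wi2], the integer is realized as the Euler number of the normal bundle to a smooth fibre. However, no Bott–Samelson resolution is used. The fibre lies over a moduli stack of bundles, where the Bruhat order is reversed and where flags of subsheaves of bounded length have fibres of arbitrarily large dimension. Ringel and Koszul dualities then carry the information back to the polynomials $n^p_{y,z}$.

Section 2 collects the required facts about the Hecke category. Section 3 relates them to parity sheaves on the stack of bundles. Theorem 1.3 is proved in Section 4, and Theorem 1.1 in Section 5. The last section contains the consequences for representation theory.

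## 2. The Hecke category and Koszul duality

In this section, certain multiplicities $q_{y,z}$ are introduced and compared with the polynomials (1.1). Varieties and stacks are over $\mathbb C$. The coefficient field $\Bbbk$ is $\mathbb Q$, or $\mathbb F_p$ with $p$ odd. Write $W=W_l$.

Following [JMW], a complex is *$*$-even* if its stalks vanish in odd degrees, and *even* if its costalks do so as well. Let $\mathrm{Fl}$ be the affine flag variety of $SL_l$, with Schubert cells $i_z:C_z\to \mathrm{Fl}$. Let $\mathcal E_z$ be the indecomposable even complex that extends the constant sheaf on $C_z$. For a finite Bruhat ideal $\Omega\subset W$, set
$$\mathcal E=\bigoplus_{z\in\Omega}\mathcal E_z,\qquad A=\operatorname{End}^\bullet(\mathcal E),\qquad \Delta_A(z)=\operatorname{Hom}^\bullet(\mathcal E,i_{z*}\Bbbk).$$
The algebra $A$ plays the role of the endomorphism algebras in [EP]. Its modules are taken to be ungraded.

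Let $\mathscr G^\vee\supset\mathscr B^\vee$ be the dual Kac–Moody group, which is again of type $\tilde A_{l-1}$. The mixed perverse sheaves of [AR] on $\mathscr B^\vee\backslash\mathscr G^\vee$ that are supported on $\Omega$ are the graded modules over a quasi-hereditary algebra $B$. Forget the grading, and denote the standard, costandard, simple and tilting $B$-modules by $\Delta(z)$, $\nabla(z)$, $\mathrm{IC}(z)$ and $T(z)$. Let
$$q^\Bbbk_{y,z}=[\Delta(z):\mathrm{IC}(y)].$$
These numbers do not depend on $\Omega$. The same numbers are obtained on $\mathscr G^\vee/\mathscr B^\vee$, because on both sides the standard and simple objects come from the biequivariant category by forgetting equivariance.

**Theorem 2.1** ([AMRW, Theorem 1.2]). *There is an equivalence from the mixed derived category of $\mathrm{Fl}$ to that of $\mathscr B^\vee\backslash\mathscr G^\vee$ which turns the shift of parity complexes into the Tate twist. It takes the parity object indexed by $z$ to the tilting object indexed by $z$, and it preserves standard and costandard objects.*

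**Corollary 2.2.** *The algebra $A$ is quasi-hereditary, with standard modules $\Delta_A(z)$. Its indecomposable tilting module indexed by $y$ contains $\Delta_A(z)$ exactly $q^\Bbbk_{y,z}$ times.*

*Proof:* Let $T=\bigoplus_z T(z)$. By Theorem 2.1, $A\cong\operatorname{End}_B(T)$ and $\Delta_A(z)\cong\operatorname{Hom}_B(T,\nabla(z))$. Hence $A$ is the Ringel dual of $B$. Its indecomposable tilting modules are the images under $\operatorname{Hom}_B(T,-)$ of the indecomposable injective $B$-modules [Ri]. By reciprocity, $\nabla(z)$ occurs $q^\Bbbk_{y,z}$ times in the injective hull of $\mathrm{IC}(y)$. $\square$

**Lemma 2.3.** *Let $I$ be a finite subset of ${}^fW$ that is convex in ${}^fW$ for the Bruhat order. If $I$ contains no $p$-exceptional pair, then $q^{\mathbb F_p}_{y,z}=q^{\mathbb Q}_{y,z}$ for all $y,z\in I$.*

*Proof:* Enlarging $\Bbbk$ changes none of the multiplicities. The mixed Whittaker category of $\mathscr G^\vee/\mathscr B^\vee$ relative to $\mathfrak S_l$ may therefore be used. Its strata are indexed by ${}^fW$, and it has the following properties ([AMRW, §6], [RW, §11]).

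- The averaging functor into it is t-exact.
- For $u\in\mathfrak S_l$ and $z\in{}^fW$, this functor takes the standard and costandard objects indexed by $uz$ to those indexed by $z$, with opposite Tate twists $\mp\ell(u)$.
- The stalks and costalks of its indecomposable parity objects are given by $n^p_{y,z}$, or by $n_{y,z}$ in characteristic zero.

A simple object is the image of the canonical map from a standard to a costandard object. Averaging therefore kills $\mathrm{IC}(y)$ for $y\notin{}^fW$, and takes the remaining simple objects to simple objects. Hence the $q^\Bbbk_{y,z}$ with $y,z\in{}^fW$ are the decomposition numbers of the Whittaker category.

Now restrict to the locally closed union of strata indexed by $I$. In both characteristics, the parity object indexed by $z$ has stalks and costalks $n_{y,z}\in v\mathbb Z[v]$ at the strata $y<z$. These are the conditions that characterize the intermediate extension. Consequently, on this union,
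$$[\mathrm{IC}(z)]=\sum_{y\in I}n_{y,z}(-1)[\Delta(y)].$$
For both fields, $(q^\Bbbk_{y,z})_{y,z\in I}$ is thus the inverse of $(n_{y,z}(-1))_{y,z\in I}$. $\square$

## 3. Parity sheaves on the stack of bundles

In this section, the numbers $q_{y,z}$ are shown to govern even complexes on a moduli stack.

Let $\mathcal X$ classify vector bundles of rank $l$ and degree zero on $\mathbb P^1$, with a full flag at $0$, and with a full flag at $\infty$ whose graded pieces are trivialized. It is the quotient of Kashiwara's thick flag scheme by a pro-unipotent group. The following facts are standard [KT, Yu].

- The stack $\mathcal X$ is smooth. Its points $j_z:\mathcal X_z\to\mathcal X$ are indexed by $W$ and have connected unipotent automorphism groups. For the identity $e$, this group is trivial.
- The codimension of $\mathcal X_z$ is $\ell(z)$, and $\mathcal X_z\subset\overline{\mathcal X_y}$ if and only if $y\le z$.
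- The union $\mathcal X_\Omega$ of the strata in a finite ideal is open. It is the quotient of a smooth variety by a unipotent group.
- Modification of the trivial bundle at $0$ defines a map $\mathsf u:\mathrm{Fl}\to\mathcal X$. Its restriction to $C_z$ is smooth, and makes $C_z$ a transversal slice to $\mathcal X_z$.

The next lemma is the Radon transform of [BBM] and [Yu]. The argument is recalled because the coefficients are modular.

**Lemma 3.1.** *There are isomorphisms $\mathsf u_!i_{z*}\Bbbk\cong j_{z!}\Bbbk[-2\ell(z)]$. The functor $\mathsf u_!$ is fully faithful on the triangulated category generated by the $i_{z*}\Bbbk$.*

*Proof:* For a simple reflection $s$, forgetting one term of the lattice chain at $0$ defines $\mathbb P^1$-bundles $\pi_s$ on $\mathrm{Fl}$ and on $\mathcal X$. They form a cartesian square with $\mathsf u$. Hence $\mathsf u_!$ commutes with $\Theta_s=\pi_s^*\pi_{s*}$, compatibly with the adjunction maps.

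Assume that $zs>z$. A computation on the fibres of $\pi_s$ shows that the cone of $\mathrm{id}[-2]\to\Theta_s$ takes $i_{z*}\Bbbk$ to $i_{zs*}\Bbbk$, and takes $j_{z!}\Bbbk$ to $j_{zs!}\Bbbk[-2]$. The first assertion is clear for $z=e$, so it follows by induction.

As $\mathcal X_e$ is open, the map
$$\operatorname{Hom}^\bullet(i_{e*}\Bbbk,i_{z*}\Bbbk)\to\operatorname{Hom}^\bullet(j_{e!}\Bbbk,\mathsf u_!i_{z*}\Bbbk)$$
is bijective: both sides are $\Bbbk$ for $z=e$, and zero otherwise. The functors $\Theta_s$ are self-adjoint up to shift. Their iterates applied to $i_{e*}\Bbbk$ generate the category, and the second assertion follows. $\square$

For a complex $\mathcal F$ on $\mathcal X_\Omega$, let $\operatorname{rk}_y\mathcal F$ be the rank of the natural map $H^\bullet(j_y^!\mathcal F)\to H^\bullet(j_y^*\mathcal F)$.

**Proposition 3.2.** *If $\mathcal F$ is an even complex on $\mathcal X_\Omega$, then for all $z\in\Omega$,*
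$$\dim H^\bullet(j_z^*\mathcal F)=\sum_{y\le z}(\operatorname{rk}_y\mathcal F)\,q^\Bbbk_{y,z}.$$

*Proof:* It may be assumed that $\mathcal F$ is indecomposable. By [JMW, §§2–3], its support is then the closure of one stratum $\mathcal X_y$. Its stalk there is one-dimensional, and $\operatorname{rk}_{y'}\mathcal F=\delta_{y,y'}$.

Let $P_z=\mathsf u_!\mathcal E_z$. The complex $\mathcal E_z$ is an iterated extension of even shifts of the $i_{z'*}\Bbbk$ with $z'\le z$. By Lemma 3.1, $P_z$ is $*$-even, is extended by zero from $\mathcal X_{\le z}$, and has a one-dimensional stalk at $z$. The same lemma shows that
$$\Phi=\operatorname{Hom}^\bullet\Big(\bigoplus_{z\in\Omega}P_z,-\Big)$$
takes values in $A$-modules. It also shows that $\Phi(j_{z!}\Bbbk)\cong\Delta_A(z)$, concentrated in even degrees.

Let $\mathcal G$ be $*$-even. It is an iterated extension of even shifts of the $j_{z!}\Bbbk$. Therefore $\Phi(\mathcal G)$ and $\operatorname{Hom}^\bullet(\mathcal G,\mathcal F)$ are concentrated in even degrees. Both functors thus turn triangles of $*$-even complexes into short exact sequences. In particular, $\Phi(\mathcal G)$ has a standard filtration, in which $\Delta_A(z)$ occurs $\dim H^\bullet(j_z^*\mathcal G)$ times.

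Apply this exactness to the triangle of the closed stratum $\mathcal X_z\subset\mathcal X_{\le z}$. It shows that
$$\operatorname{Hom}^\bullet(P_z,\mathcal G)\to \operatorname{Hom}^\bullet(j_z^*P_z,j_z^*\mathcal G)$$
is surjective. Hence there is a map $P\to\mathcal G$ that is surjective on all stalks, where $P$ is a finite sum of even shifts of the $P_z$. In the triangle $\mathcal G'\to P\to\mathcal G$, the complex $\mathcal G'$ is again $*$-even. The result is a commutative diagram with exact rows:
$$\begin{array}{ccccccc}
0\to&\operatorname{Hom}^\bullet(\mathcal G,\mathcal F)&\to&\operatorname{Hom}^\bullet(P,\mathcal F)&\to&\operatorname{Hom}^\bullet(\mathcal G',\mathcal F)&\to0\\
&\downarrow&&\downarrow&&\downarrow\\
0\to&\operatorname{Hom}_A(\Phi\mathcal G,\Phi\mathcal F)&\to&\operatorname{Hom}_A(\Phi P,\Phi\mathcal F)&\to&\operatorname{Hom}_A(\Phi\mathcal G',\Phi\mathcal F).
\end{array}$$
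The middle arrow is bijective, so the left arrow is injective for every $*$-even $\mathcal G$. Applied to $\mathcal G'$, this makes the right arrow injective, so the left arrow is bijective. Applied to $\mathcal G'$ once more, this makes the right arrow bijective. As $\Phi P$ is projective, it follows that $\operatorname{Ext}^1_A(\Phi\mathcal G,\Phi\mathcal F)=0$.

Taking $\mathcal G=j_{z!}\Bbbk$ shows that $\Phi\mathcal F$ is a tilting module. Taking $\mathcal G=\mathcal F$ shows that its endomorphism ring is $\operatorname{End}^\bullet(\mathcal F)$. This finite-dimensional graded algebra is local, because its degree zero part is local. Thus $\Phi\mathcal F$ is the indecomposable tilting module indexed by $y$, and Corollary 2.2 applies. $\square$

## 4. Spiral bundles

In this section, an even complex is constructed whose rank at one stratum detects the divisibility of $N_m(x)$ by $p$. The data $a,x,k,m$ are as in Theorem 1.3, and $r=(a-1)k$.

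A reduced expression of $x$ begins with $s_0$. Each later letter can be found in the spiral word at most $a-1$ positions after the preceding one. Hence $N_m(x)>0$.

### 4.1. Bundles on a weighted projective line

Let $\mathbb X=\mathbb P(1,a)$ be the projective line with one orbifold point of order $a$, placed at $0$. By [GL], its coherent sheaves form a hereditary category, and every vector bundle is a sum of line bundles $\mathcal O(i)$. Moreover, with $\omega=\mathcal O(-a-1)$,
$$\dim\operatorname{Hom}(\mathcal O(i),\mathcal O(j))=\max\{0,\lfloor (j-i)/a\rfloor+1\},\qquad \operatorname{Ext}^1(G,G'\otimes\omega)^*\cong\operatorname{Hom}(G',G).\tag{4.1}$$
The class of $\bigoplus\mathcal O(\lambda_i)$ in the Grothendieck group is determined by its degree $\sum\lambda_i$ and by the residues of the $\lambda_i$ modulo $a$. The bundle is *rigid*, that is, it has no self-extensions, if the $\lambda_i$ differ by at most $a$. A subsheaf of rank $j$ has degree at most the sum of the $j$ largest $\lambda_i$.

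A bundle on $\mathbb X$ is the same as a bundle on $\mathbb P^1$ with a partial flag at $0$. The stack $\mathcal B$ of bundles with a given class of rank $l$ is therefore smooth and irreducible. Rotation of the lattice chain at $0$ identifies $\mathcal X$ with its analogue in any degree. Forgetting structure then gives a smooth surjection $\mathcal X\to\mathcal B$ with connected fibres.

The preimage of a point $G\in\mathcal B$ is irreducible, and its strata form a union of cosets $\mathfrak S_lz$. Its open stratum is thus indexed by an element
$$z(G)\in{}^fW_l,\qquad \ell(z(G))=\dim\operatorname{Ext}^1(G,G).\tag{4.2}$$
Twisting by $\mathcal O(a)$ is a rotation of the lattice chain, so it does not change $z(G)$.

Let $\mathcal B_0$ be the stack attached to the class of $\bigoplus_{i=1}^a\mathcal O(i)$. Here the flags at $0$ are full. Regard $W_a$ as a group of permutations of $\mathbb Z$. The point of $\mathcal B_0$ indexed by $y\in{}^fW_a$ is then
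$$E_y=\bigoplus_{i=1}^a\mathcal O(y^{-1}(i)).$$

Let $\sigma_m=s_0s_1\cdots s_{m-1}\in{}^fW_a$. Then $\sigma_m^{-1}(a)=a+m$, and $\sigma_m^{-1}$ is increasing on $\mathbb Z\setminus a\mathbb Z$. Hence
$$E_{\sigma_m}=K\oplus M',\qquad M'=\mathcal O(a+m),\qquad K=K_m=\bigoplus_{i=1}^{a-1}\mathcal O(\kappa_i),$$
where $\kappa_1<\dots<\kappa_{a-1}<\kappa_1+a$ and $\sum\kappa_i=\binom a2-m$. In particular, $K$ is rigid. Summing the inequalities $\kappa_i\ge\kappa_{a-1}-a+i$ gives
$$\kappa_{a-1}\le a-\frac m{a-1}\le a-r.\tag{4.3}$$

**Definition 4.1.** Let $M=M'(ak)$, $V=\bigoplus_{i=1}^a\mathcal O(k+i)$ and
$$E=V\oplus(K\otimes\omega).$$
Henceforth $l=2a-1$, $\mathcal B$ is the stack attached to the class of $E$, and $w=z(E)$.

**Lemma 4.2.** *There is an exact sequence $0\to K\to V\to M\to0$. Moreover, $\operatorname{Ext}^1(E,E)=\operatorname{Ext}^1(V,K\otimes\omega)$, and $\ell(w)$ has the value stated in Theorem 1.3.*

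*Proof:* The bundles $K\oplus M$ and $V$ have the same class. As $V$ is rigid, it is the dense point of the corresponding stack. The space of self-extensions of $K\oplus M$ is $\operatorname{Ext}^1(M,K)$. The universal extension is therefore a smooth chart around $K\oplus M$, and its general member is $V$.

The second assertion follows from (4.1), (4.3) and the rigidity of $V$ and $K$. It gives
$$\ell(w)=\dim\operatorname{Hom}(K,V)=\dim\operatorname{End}(K)+\dim\operatorname{Hom}(K,M).$$
The first term is $\binom a2$. By (4.2), $\dim\operatorname{Ext}^1(M',K)=m$. No $\kappa_i$ is congruent to $m$ modulo $a$, so (4.1) yields $\dim\operatorname{Hom}(K,M')=m+a-1$. The second term is therefore $m+a-1+r$. $\square$

### 4.2. Flags of subsheaves

Let $\lambda_1>\dots>\lambda_a$ be the degrees of the summands of $E_x$. Consider flags of subsheaves
$$0=S_0\subset S_1\subset\dots\subset S_a=S,$$
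where $S\in\mathcal B_0$ and $S_i/S_{i-1}$ has the class of $\mathcal O(\lambda_i)$. Stacks of such flags go back to Laumon [Lau]. Flag Quot schemes are used to resolve splitting loci in [Lin].

Every stack of flags of coherent sheaves on $\mathbb X$ is smooth, because $\operatorname{Ext}^2$ vanishes. Let $\mathcal R$ be the connected component that contains the Harder–Narasimhan flag of $E_x$. On the dense open part where all subquotients are line bundles, the flag splits and equals that flag. Hence $\mathcal R\to\mathcal B_0$ is a resolution of the closure of the point $E_x$, which has codimension $k$.

Let $\widetilde{\mathcal B}$ classify a flag in $\mathcal R$ together with an embedding of $S$ as a subsheaf of a bundle $G\in\mathcal B$. This stack is smooth, and $\pi:\widetilde{\mathcal B}\to\mathcal B$ is representable and projective. Let $\Omega=\{z\le w\}$, and let $\mathcal F_\Bbbk$ be the pullback of $\pi_*\Bbbk$ to $\mathcal X_\Omega$.

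**Lemma 4.3.** *The complex $\mathcal F_\Bbbk$ is even, and the dimensions of its stalks do not depend on $\Bbbk$.*

*Proof:* Pull $\pi$ back along the smooth map $C_z\to\mathcal B$. The result is a smooth variety $\widetilde C_z$, projective over $C_z$. The diagonal torus of $GL_l$ and the loop rotations act on it.

Over the centre of $C_z$, a fixed subsheaf is a direct sum of subsheaves of the line summands. Each nonzero piece is defined by orders of vanishing at $0$ and $\infty$. There are thus finitely many fixed flags.

Choose a general cocharacter that contracts $C_z$ to its centre. The central fibre consists of the points of $\widetilde C_z$ that have a limit in the opposite direction. By [BB], it is paved by affine spaces. This proves the assertions about stalks. Since $\widetilde{\mathcal B}$ is smooth, the assertion about costalks follows by Verdier duality. $\square$

Let $Q$ be the Quot scheme of subsheaves $S\subset V$ with $S\in\mathcal B_0$. The quotient $V/S$ is a torsion sheaf of class $[M]-[M']$. Hence $Q$ is smooth and projective, of dimension $\dim\operatorname{Hom}(S,V/S)=ak$. The spaces
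$$\operatorname{Ext}^1(V/S,K\otimes\omega)\cong\operatorname{Hom}(K,V/S)^*$$
form a vector bundle $\mathcal K$ of rank $r$ on $Q$. Let $F=Q\times_{\mathcal B_0}\mathcal R$. The pullback of $\mathcal K$ to $F$ is also denoted by $\mathcal K$.

**Lemma 4.4.** *The variety $F$ is smooth, projective and irreducible of dimension $r$. The Euler number of $\mathcal K$ on $F$ is $\pm N_m(x)$.*

This lemma is proved in Subsection 4.3.

**Lemma 4.5.**

1. *The number $\operatorname{rk}_w\mathcal F_\Bbbk$ is $1$ if $N_m(x)\ne0$ in $\Bbbk$, and $0$ otherwise.*
2. *If $y\le w$ and $\operatorname{rk}_y\mathcal F_\Bbbk\neq0$, then $y\in{}^fW_l$ and $\ell(w)-\ell(y)\le2r$.*

*Proof:* Let $H=\operatorname{Ext}^1(V,K\otimes\omega)$, and let $G_\eta$ be the extension defined by $\eta\in H$. By Lemma 4.2, the map $H\to\mathcal B$ is smooth at $0$, and hence everywhere by scaling. The preimage of $E$ is $\{0\}$. The variety $\widetilde H=H\times_{\mathcal B}\widetilde{\mathcal B}$ is now determined.

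By (4.3), the summands of $K\otimes\omega$ have degree less than $-r$. Those of $V$ have degree greater than $k$. The gap between them thus exceeds $ak$.

Let $S\subset G_\eta$ belong to $\mathcal B_0$, so that $\deg S=\deg V-ak$. If $S\cap(K\otimes\omega)$ had rank $j\ge1$, the image of $S$ in $V$ would have rank $a-j$. This would give $\deg S<\deg V-jak$, which is impossible. Hence $S$ embeds in $V$.

It follows that every line summand of $S$ has degree at least $k+1-ak=1-r$. Therefore $\operatorname{Hom}(S,K\otimes\omega)=0$. A point $S\in Q$ thus lifts to $G_\eta$ in at most one way. It lifts if and only if $\eta$ lies in
$$\ker\big(H\to\operatorname{Ext}^1(S,K\otimes\omega)\big)=\operatorname{Ext}^1(V/S,K\otimes\omega).$$
Consequently $\widetilde H$ is the total space of $\mathcal K$ over $F$, and the fibre over $0$ is the zero section.

By smooth base change, $\operatorname{rk}_w\mathcal F_\Bbbk$ is the rank of $H^\bullet_F(\widetilde H,\Bbbk)\to H^\bullet(F,\Bbbk)$. Under the Thom isomorphism, this map is multiplication by the Euler class of $\mathcal K$. Part (1) now follows from Lemma 4.4.

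For part (2), let $G$ be the image of $\mathcal X_y$ in $\mathcal B$. Let $j:Y\to\mathcal X_\Omega$ be the preimage of $G$, and let $\iota:\mathcal X_y\to Y$ be the inclusion. The map that defines $\operatorname{rk}_y$ factors through
$$\iota^!j^!\mathcal F_\Bbbk\to\iota^*j^!\mathcal F_\Bbbk.$$
The stack $Y$ is smooth, and $j^!\mathcal F_\Bbbk$ has locally constant cohomology. This arrow therefore vanishes on stalks if $\iota$ has positive codimension. Hence $y=z(G)\in{}^fW_l$.

Since $y\le w$, the locus $\{\eta:G_\eta\cong G\}$ is nonempty, of dimension $\ell(w)-\ell(y)$. It lies in the image of $\widetilde H$, which has dimension at most $2r$. $\square$

**Proof of Theorem 1.3.** Let
$$I=\{y\in{}^fW_l: y\le w,\ \ell(w)-\ell(y)\le2r\}.$$
By Proposition 3.2 and Lemmas 4.3 and 4.5(2), for every $z\in I$,
$$\sum_{y\in I}(\operatorname{rk}_y\mathcal F_{\mathbb Q})\,q^{\mathbb Q}_{y,z}=\sum_{y\in I}(\operatorname{rk}_y\mathcal F_{\mathbb F_p})\,q^{\mathbb F_p}_{y,z}.$$
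Suppose that $I$ contains no $p$-exceptional pair. By Lemma 2.3, the two unitriangular matrices in this equation coincide. Hence $\operatorname{rk}_w\mathcal F_{\mathbb Q}=\operatorname{rk}_w\mathcal F_{\mathbb F_p}$. Since $p$ divides $N_m(x)\neq0$, this contradicts Lemma 4.5(1). $\square$

### 4.3. Proof of Lemma 4.4

For $S\in Q$, the space $\operatorname{Ext}^1(S,V)$ is a quotient of $\operatorname{Ext}^1(V,V)=0$. Hence $Q$ is open in the vector bundle with fibres $\operatorname{Hom}(S,V)$ over an open substack of $\mathcal B_0$. As $\mathcal R$ is smooth and irreducible, so is $F$, and $\dim F=ak-k=r$. This presupposes that $F$ is nonempty, which follows from the computation below.

Let $\xi^x\in H^{2k}(\mathcal B_0,\mathbb Z)$ be the class of the closure of $E_x$. The map $Q\to\mathcal B_0$ is smooth, so the fundamental class of $F$ pushes forward to the pullback of $\xi^x$ to $Q$. Thus
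$$\int_Fc_r(\mathcal K^*)=\int_Qc_r(\mathcal K^*)\,\xi^x.$$

The inclusion $K\to V$ of Lemma 4.2 defines a section of $\mathcal K^*$. Its zero scheme consists of the $S$ that contain $K$. This is the Quot scheme of subsheaves of $M$ of class $[M']$, namely
$$\mathbb P\operatorname{Hom}(M',M)\cong\mathbb P^k.$$
It is smooth of the expected codimension $r$. The integral therefore equals $\int_{\mathbb P^k}f^*\xi^x$, where $f:\mathbb P^k\to\mathcal B_0$ classifies an extension
$$0\to K\boxtimes\mathcal O\to\mathcal S\to M'\boxtimes\mathcal O(-1)\to0.$$

Scaling the extension class to zero gives a homotopy from $f$ to the map that classifies the split family. That map factors through $B\mathbb G_m\to\mathcal B_0$, where $\mathbb G_m$ acts on $E_{\sigma_m}=K\oplus M'$ by scaling $M'$. It remains to restrict $\xi^x$ to this copy of $B\mathbb G_m$.

The class $\xi^x$ pulls back to the torus-equivariant Schubert class of $x$ on the affine flag variety of $SL_a$. The formula of Andersen–Jantzen–Soergel and Billey ([AJS, Appendix D], [Bi]; see [Ku, Chapter XI] for Kac–Moody groups) states that
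$$\xi^x|_{\sigma_m}=\sum\beta_{i_1}\cdots\beta_{i_k}.$$
The sum is over the reduced subwords $s_{i_1}\cdots s_{i_k}=x$ of $s_0\cdots s_{m-1}$. The roots $\beta_i=s_0\cdots s_{i-1}(\alpha_i)$ are, up to a common sign, the tangent weights of the cell $C_{\sigma_m}$.

That tangent space is
$$\operatorname{Ext}^1(E_{\sigma_m},E_{\sigma_m})=\operatorname{Ext}^1(M',K),$$
on which $\mathbb G_m$ acts with the single weight $-1$. Hence $f^*\xi^x=\pm N_m(x)h^k$, where $h$ is the hyperplane class. $\square$

**Remark 4.6.** The proof identifies $N_m(x)$ with the degree of a splitting locus. Classes of splitting loci were computed by H. Larson [La]. On Picard varieties, they were related to reduced words in [LLV].

## 5. Hahn polynomials in level seven

In this section, Theorem 1.3 is applied with $a=4$. For $d\ge1$, let
$$x_d=s_0\,(s_1s_3)(s_0s_2)(s_1s_3)\cdots\in W_4,$$
with $2d-1$ bracketed factors. Between two successive occurrences of a letter, both of its neighbours occur. Hence no braid move ever applies, and the only available commutations lie within a bracket. The word is therefore reduced, of length $4d-1$, and $x_d\in{}^fW_4$.

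**Lemma 5.1.** *If $m=4t+6d-2$ with $t\ge0$, then*
$$N_m(x_d)=\frac{(t+1)_{3d-1}}{(4d-1)!}\,g_d(t).$$

*Proof:* A reduced subword for $x_d$ starts at a position divisible by $4$. In each bracket, the first letter lies at an odd distance from the preceding letter. The second lies at a further distance congruent to $2$ modulo $4$. All such choices are allowed. Hence
$$\sum_mN_m(x_d)\zeta^m=\frac{\zeta}{1-\zeta^4}\left(\frac{\zeta}{1-\zeta^2}\cdot\frac{\zeta^2}{1-\zeta^4}\right)^{2d-1}\frac1{1-\zeta}=\frac{\zeta^{6d-2}(1+\zeta)}{(1-\zeta^2)^{2d}(1-\zeta^4)^{2d}}.$$
Put $u=\zeta^2$ and $\tau=u^2$. The required number is the coefficient of $u^{2t}$ in $(1+u)^{2d}(1-u^2)^{-4d}$.

The Chebyshev polynomial $T_d$ satisfies $T_d(1+2Y)=\sum_i\gamma_iY^i$. In particular, the $\gamma_i$ are integers. The even part of $(1+u)^{2d}$ is
$$(1-\tau)^d\,T_d\!\left(\frac{1+\tau}{1-\tau}\right)=\sum_{i=0}^d\gamma_i\tau^i(1-\tau)^{d-i}.$$
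Extracting the coefficient of $\tau^t$ gives
$$N_m(x_d)=\sum_{i=0}^d\gamma_i\binom{t+3d-1}{3d+i-1},$$
which is the stated formula. $\square$

**Lemma 5.2.** *If $d=2^\nu$ with $\nu\ge1$, then $g_d$ is irreducible over $\mathbb Q$.*

*Proof:* Write
$$G(t)=\frac{g_d(t)}{(3d)_d}=\sum_{i=0}^d b_i\,t(t-1)\cdots(t-i+1),\qquad b_i=\frac{\gamma_i}{(3d)_i}.$$
Let $\operatorname{ord}$ be the $2$-adic valuation. For $0<j<d$, one has $\operatorname{ord}(d^2-j^2)=2\operatorname{ord}(j)$ and $\operatorname{ord}(3d+j)=\operatorname{ord}(j)$. Moreover, $\operatorname{ord}((2i)!)=i+\operatorname{ord}(i!)$. By (1.2), it follows that
$$\operatorname{ord}(b_i)=i+\nu-\operatorname{ord}(i)\qquad(1\le i\le d).$$
This number exceeds $i$ when $i<d$, and equals $d$ when $i=d$.

Put $X=2t+1$, so that
$$2^i\,t(t-1)\cdots(t-i+1)=(X-1)(X-3)\cdots(X-2i+1).$$
Then $G\in\mathbb Z_{(2)}[X]$, and
$$G\equiv1+(X-1)^d\equiv X^d\pmod 2.$$
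By the Chu–Vandermonde identity, the constant term in $X$ is
$$G(-\tfrac12)=\sum_{i=0}^d\frac{(-d)_i(d)_i}{i!\,(3d)_i}=\frac{(2d)_d}{(3d)_d}.$$
Its valuation is $\operatorname{ord}(2d)-\operatorname{ord}(3d)=1$. Eisenstein's criterion applies. $\square$

**Example 5.3.** For $d=2$, one has $21G=4t^2+24t+21=X^2+10X+10$.

**Proof of Theorem 1.1.** Irreducibility is Lemma 5.2. Take $a=4$, $x=x_d$, $k=4d-1$ and $m=4t+6d-2$. The hypothesis $t\ge8d$ gives $m\ge9k$. By Lemma 5.1, a prime $p>4d$ that divides $g_d(t)$ also divides $N_m(x_d)$. Theorem 1.3 gives an exceptional pair below an element $w$, where
$$\ell(w)=m+12d+6=L,\qquad L-\ell(y)\le6k<24d.$$

It remains to see that $w$ depends only on $L$. Twelve further steps of the spiral lower each $\kappa_i$ by $4$, so $K_{m+12}=K_m(-4)$. Hence
$$E(-4d)=\bigoplus_{i=0}^3\mathcal O(i)\oplus(K_{L-6}\otimes\omega).$$
This bundle depends only on $L$, and $w=z(E)=z(E(-4d))$. $\square$

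## 6. Decomposition numbers and tilting characters

In this final section, Corollary 1.2 is proved and exceptional pairs are translated into representation theory.

**Proof of Corollary 1.2.** Erdős [Er] proved that if $g$ is irreducible of degree at least two and $X$ is large, then $g(1)\cdots g(X)$ has a prime factor greater than $X\log X$. Apply this to $g_2$. For large $X$, such a prime divides $g_2(t)$ for some $16\le t\le X$. Theorem 1.1 gives an exceptional pair with $\ell(z)\le4X+40$. This proves part (1).

For part (2), choose a power of two $d>\max\{1,1/\varepsilon\}$, and put $D=g_d(0)$. The polynomial $g_d(Dt)/D$ has integer coefficients and constant term $1$, so it has no fixed prime divisor. It is irreducible by Lemma 5.2. By Bunyakovsky's conjecture, it takes infinitely many prime values $p\asymp t^d$. For these, Theorem 1.1 gives
$$\ell(z)\le4Dt+18d+4=O(p^{1/d}).\qquad\square$$

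**Proposition 6.1.** *Let $p>7$, and let $(y,z)$ be a $p$-exceptional pair in $W_7$.*

1. *For some $u\in\mathfrak S_7$, the graded decomposition number indexed by $(uy,z)$, in a regular block of a generalized blob algebra of level $7$, differs between characteristics $0$ and $p$.*
2. *The tilting module of $SL_7$ with highest weight $\lambda=z\cdot0$ has a different character from its quantum counterpart at a $p$-th root of unity. If $\theta$ is the highest root, then $\langle\lambda+\rho,\theta^\vee\rangle<p(\ell(z)+1)$.*
3. *There are partitions $\lambda,\mu$ with at most seven rows, in a block of weight less than $6(\ell(z)+1)$, for which $[S^\mu:D^\lambda]$ differs between the symmetric group in characteristic $p$ and the complex Hecke algebra at a primitive $p$-th root of unity.*

*Proof:* Part (1) follows from (1.1) and [BCH, Corollary B], which identifies these decomposition numbers with the polynomials $h^p$.

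The Weyl module of highest weight $y\cdot0$ occurs $n^p_{y,z}(1)$ times in the modular tilting module [RW], and $n_{y,z}(1)$ times in the quantum one [So]. These numbers differ, because $n^p_{y,z}-n_{y,z}$ is nonzero and has non-negative coefficients [JW]. At most $\ell(z)$ walls orthogonal to $\theta$ separate $\lambda$ from $0$. This proves part (2).

Represent $z\cdot0$ by a partition $\lambda$ with $\lambda_7=0$, and $y\cdot0$ by a partition $\mu$ of the same size. Then $\lambda$ is $p$-regular and $|\lambda|<6p(\ell(z)+1)$. By Schur–Weyl duality [Do, Chapter 4], the two tilting multiplicities are the two decomposition numbers in part (3). $\square$

Andersen's conjecture asserts equality of characters in part (2) when $\langle\lambda+\rho,\theta^\vee\rangle<p^2$. James's conjecture asserts equality in part (3) when the weight is less than $p$. By Corollary 1.2(1), both fail with seven rows for infinitely many primes.

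Under Bunyakovsky's conjecture, they still fail with seven rows when these bounds are lowered to $p^{1+\varepsilon}$ and $p^\varepsilon$, for every $\varepsilon>0$.
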